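# Rank-two matrix completion is NP-hard even if any constant rank is allowed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every constant $R$ it is NP-hard to complete a partial real matrix with rank at most $R$, even when it has a perfectly incoherent $\pm1$ completion of rank two. The output need not be bounded or positive semidefinite. Hardness persists if the output only has to match the signs of all but a small constant fraction of the observed entries. Thus minimum completion rank and the sign-rank of a partial matrix have no constant-factor approximation unless P = NP. We also prove a gap of 3 versus $R$ for the minrank of graphs, over all fields simultaneously.

## 1. Introduction

A partial matrix $M$ has a set $\Omega$ of observed entries. A *completion* is a full matrix that agrees with $M$ on $\Omega$. Suppose $M$ has a completion of very small rank. Can we efficiently find one of rank 100, or of any other fixed rank?

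### Previous results

**Unrestricted completions.** Peeters [18] proved that deciding whether there is a completion of rank at most $k$ is NP-hard for each $k\ge3$. Gillis and Glineur [12] proved that least-squares fitting with missing data is NP-hard at rank one. Neither result lets the output have larger rank. For unrestricted real completion, the NP-hardness results I know of give an approximation factor below 2.

**Restricted completions.** Hardt, Meka, Raghavendra and Weitz [14] raised the question of rank slack. Assuming hardness of approximate graph coloring, they proved a gap of 3 versus any constant, *provided the entries of the output are bounded by a constant*. They also treated mean squared error under that proviso. Their assumptions now follow from P ≠ NP, by Fei, Minzer and Wang [9] and OpenAI [17]. Chawin and Haviv [5, 6] proved gaps of $k$ versus $2^{(1-o(1))k/2}$ for large $k$, again for bounded or positive semidefinite outputs.

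**Finite fields.** Over each fixed finite field, constant-factor hardness of minrank is due to [5], and a gap of 3 versus any constant follows from [9]. Guruswami, Ren and Tang [13] obtain large rank gaps over finite fields when arbitrary linear constraints replace observed entries.

Boundedness is a real restriction. Take the $n\times n$ partial matrix with ones on the diagonal, zeros below it and missing entries above it, extending Example 2 of [12]. The rank-one matrices $(\epsilon^{i-j})$ fit it arbitrarily well. Yet any two rows differ in an observed column, so bounded matrices that fit it well entrywise have rank growing with $n$. The reductions from coloring cover all factor vectors by finitely many small balls, and this step is unavailable for unbounded outputs.

### New results

**Theorem 1.** For every integer $R\ge2$ there are constants $\gamma>0$ and $\Delta$, and a deterministic polynomial-time reduction from 3SAT with the following properties. It outputs a square partial matrix $M$ with observed entries in $\{\pm1\}$, at most $\Delta$ in each row and column.

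* If the formula is satisfiable, $M$ has a $\pm1$ completion of rank 2. This completion has coherence 1, and its two nonzero singular values are equal.
* If the formula is unsatisfiable, both of the following hold.
  * **(a)** Every real matrix $X$ of rank at most $R$ has $X_{ij}M_{ij}\le0$ for at least $\gamma|\Omega|>0$ observed entries.
  * **(b)** Over every field, a matrix that is nonzero where $M=+1$ and zero where $M=-1$ has rank greater than $R$.

Coherence 1 means that all rows of the two $n\times2$ matrices of singular vectors have squared norm $2/n$.

**Corollary 2.** For every $R\ge 2$ there is $\gamma>0$ for which it is NP-hard to distinguish partial $\pm1$ matrices with a rank-two completion from those with
$$\inf_{\operatorname{rank}X\le R}\ \frac1{|\Omega|}\sum_{(i,j)\in\Omega}(X_{ij}-M_{ij})^2\ \ge\ \gamma .$$
The following are NP-hard to approximate within any constant factor:

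* the minimum rank of a completion, over any field;
* the sign-rank of a partial sign matrix, that is, the least rank of a real $X$ with $X_{ij}M_{ij}>0$ on $\Omega$.

Rank two is optimal, since rank-one completability is decidable in polynomial time.

For a graph $H$, the minrank $\operatorname{minrk}_{\mathbb F}(\overline H)$ of its complement is the least rank of a matrix over $\mathbb F$ with nonzero diagonal that vanishes on all ordered pairs adjacent in $H$.

**Corollary 3.** For every $R\ge3$ it is NP-hard to distinguish 3-colorable graphs $H$, which have $\operatorname{minrk}_{\mathbb F}(\overline H)\le3$ over every field, from graphs with $\operatorname{minrk}_{\mathbb F}(\overline H)>R$ over every field.

The results concern constant $R$ and worst-case observation patterns. They do not cover the sign-rank of fully observed matrices.

### Ideas and credit

The idea of passing from low rank to bicliques appears in Gillis and Glineur [12, Lemmas 2 and 5]. A rank-one fit to incomplete data may be unbounded. Nevertheless, one can rescale its factors on the relevant block, threshold, and read off a *biclique*.

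Our decoding at rank $R$ is similar, using Forster's theorem to rescale each block separately. Large sign-constant bicliques in low-rank matrices were known [1]. We need more: each side must come from a short list chosen without knowing the other block. We then build instances that defeat every such system of lists.

The encoding adapts OpenAI's coloring reduction [17]. From it we take circle-valued phases, sums of layers with geometrically distributed coefficients, a full layer that absorbs random shifts, junta decoding, and the device of lowering one coefficient. That proof follows a single global Lipschitz function obtained from an independent set. Our rescalings differ from block to block and give only lists that intersect. Lemma 9 shows that this weaker information suffices. Together with a different arrangement of the layers, it replaces the alignment lemma of [17]. We use no theorem from [9] or [17].

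## 2. Tools

A *Label Cover* instance is a bipartite multigraph $(U,V,E)$ without isolated vertices, with alphabets $\Sigma,\Gamma$ and a map $\pi_e:\Sigma\to\Gamma$ for each edge. Write $u(e)\in U$ and $v(e)\in V$ for the endpoints of $e$. A labeling $\ell$ satisfies $e$ if $\pi_e(\ell(u(e)))=\ell(v(e))$. The *value* is the largest fraction of edges satisfied by one labeling.

We use four published results.

**Label Cover [2, 8, 19].** For every $\sigma>0$, 3SAT reduces in polynomial time to Label Cover with constant alphabets and bounded degree. Satisfiable formulas give value 1, and unsatisfiable formulas give value at most $\sigma$.

**Forster's theorem [10].** Let $S\subset\mathbb R^R$ be finite with $|S|\ge R$, and suppose any $R$ of its vectors are linearly independent. Then there is an invertible $G$ such that the unit vectors $\hat a=Ga/\|Ga\|$ satisfy $\mathbb E_{a\in S}\,\hat a\hat a^{\mathsf T}=I/R$.

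For a function on a product space, call coordinate $i$ *active* at a point if the function is nonconstant when coordinate $i$ alone varies.

**Friedgut's theorem [11; 16, §10.3].** Let $h$ be a $\{0,1\}$-valued function on a power of a finite probability space whose atoms all have probability at least $\lambda_0>0$. Suppose $\sum_i\Pr[i\text{ active}]\le B$. Then $h$ agrees, with probability at least $1-\varepsilon$, with a $\{0,1\}$-valued function of a number of coordinates bounded in terms of $\lambda_0,B,\varepsilon$ only.

**Katona's theorem [15].** If $\mathcal F$ is a pairwise intersecting family of $k$-sets, $k\ge1$, then at least $|\mathcal F|$ sets of size $k-1$ are contained in members of $\mathcal F$.

We also use Khot's smoothing construction [20].

**Lemma 4.** For any fixed $\eta>0$, the Label Cover instances above may be taken *$\eta$-smooth*: for each $u\in U$ and distinct $a,a'\in\Sigma$, a uniform edge $e$ at $u$ has $\Pr[\pi_e(a)=\pi_e(a')]\le\eta$.

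*Proof.* Let $k=\lceil1/\eta\rceil$. Create an edge for each $(e_1,\dots,e_k,i)\in E^k\times[k]$. Its left endpoint is $(u(e_1),\dots,u(e_k))$. Its right endpoint consists of $i$ and the same tuple with $v(e_i)$ in position $i$. Labels are tuples, and the projection applies $\pi_{e_i}$ in position $i$ only.

Perfect completeness and boundedness of the degree are preserved. Conditioning on $i$ and on the other $k-1$ edges shows that the value does not increase. Two labels that differ in position $j$ can collide only if $i=j$. ∎

## 3. Bicliques from low rank

Fix $R$, and put
$$p=60,\qquad C=\tfrac1p\mathbb Z/\mathbb Z,\qquad N=(17R)^R,\qquad \delta=\min\Big\{\frac1{4R^2N},\ (2p)^{-3pR}\Big\}.$$
For $\alpha\in\mathbb R/\mathbb Z$, let $|\alpha|$ be its distance from $0$. For a finite set $Z$, two points of $C^Z$ are *neighbors* if they differ by at most $1/p$ in every coordinate. Each point is its own neighbor.

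A *menu* on a finite set $P$ is a family of at most $N$ subsets of $P$, each of size at least $\delta|P|$.

**Lemma 5.** Let $X$ be a real matrix of rank at most $R$ with no zero entry. One can choose a menu $\mathcal A(P)$ on each nonempty set $P$ of rows, and a menu $\mathcal B(P')$ on each nonempty set $P'$ of columns, with the following property. For all $P,P'$ there are $A\in\mathcal A(P)$ and $B\in\mathcal B(P')$ such that $X$ has constant sign on $A\times B$.

*Proof.* Write $X_{ij}=\langle a_i,b_j\rangle$ with $a_i,b_j\in\mathbb R^R$. Replace every vector by $R$ slightly perturbed copies. Do this so that all signs of inner products are preserved and the copies on each side are distinct and in general position.

Apply Forster's theorem to the copies belonging to $P$, obtaining $G_P$ and unit vectors $\hat a$. Do the same for $P'$, obtaining $G'_{P'}$ and unit vectors $\hat b$.

Fix a partition of the unit sphere into at most $N$ cells of diameter at most $1/(4R)$. It exists because a maximal $1/(8R)$-separated set has at most $(1+16R)^R$ points. Call a cell *heavy* for $P$ if it contains at least a $\delta$ fraction of the vectors $\hat a$. For each heavy cell, put into $\mathcal A(P)$ the set of rows that have a copy in that cell. This is a menu, and it depends only on $P$. Define $\mathcal B(P')$ in the same way.

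Given $P$ and $P'$, let $T$ be $G_P^{-\mathsf T}(G'_{P'})^{-1}$ divided by its Frobenius norm. Then $\hat a^{\mathsf T}T\hat b$ has the sign of $\langle a,b\rangle$ and has absolute value at most 1. For independent uniform copies,
$$\mathbb E(\hat a^{\mathsf T}T\hat b)^2=1/R^2 .$$
Pairs involving a cell that is not heavy have probability at most $2N\delta\le1/(2R^2)$. So some pair lying in two heavy cells has $|\hat a^{\mathsf T}T\hat b|\ge1/(\sqrt2R)$. Moving both vectors within their cells changes this quantity by at most $1/(2R)$. Its sign is therefore constant on the two cells. ∎

The next lemma uses a derivative argument of the kind that Dinur and Safra [7] combined with Friedgut's theorem.

Let $\mathbb F$ be a field and let $a:C^Z\to\mathbb F^R$ be any map. For $w\in C^Z$ and $\xi\in\{0,1\}^Z$, define
$$W(w,\xi)=\operatorname{span}\{a(w'):\ |w'_i-w_i|\le\xi_i/p\ \text{ for all }i\}.$$
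Regard $W$ as a function of the coordinates $\zeta_i=(w_i,\xi_i)$. Let $w$ be uniform and, independently, let the $\xi_i$ be independent bits with mean $\lambda$.

**Lemma 6.** For some $\lambda\in[1/3,2/3]$ we have $\sum_i\Pr[i\text{ active for }W]\le3pR$.

*Proof.* The polynomial $\Phi(\lambda)=\mathbb E\dim W$ takes values in $[0,R]$ on $[0,1]$. Hence $\Phi'(\lambda)\le3R$ for some $\lambda\in[1/3,2/3]$. Also
$$\Phi'(\lambda)=\sum_i\mathbb E\big[\dim W|_{\xi_i=1}-\dim W|_{\xi_i=0}\big],$$
and every difference is nonnegative.

Fix all coordinates except $i$, and let $W_c$ be the value at $\zeta_i=(c,0)$. The value at $(c,1)$ is $W_{c-1/p}+W_c+W_{c+1/p}$. If this equals $W_c$ for every $c\in C$, then all these spaces coincide and $i$ is inactive. So when $i$ is active, the difference is at least 1 for at least one of the $p$ values of $w_i$. The $i$th summand is therefore at least $\Pr[i\text{ active}]/p$. ∎

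The first consequence replaces Lemma 5 over arbitrary fields.

**Lemma 7.** For every $a:C^Z\to\mathbb F^R$ there are a set $A\subseteq C^Z$ of density at least $\delta$ and a subspace $W^*$ such that, for all $w\in A$,
$$a(w)\in W^*\subseteq\operatorname{span}\{a(w'):w'\text{ a neighbor of }w\}.$$

*Proof.* Take $\lambda$ from Lemma 6. The $\zeta_i$ are independent and determine $W$, so the Shannon entropy of $W$ satisfies
$$H(W)=\sum_i I(W;\zeta_i\mid\zeta_{<i})\le\sum_i I(W;\zeta_i\mid\zeta_{\ne i})=\sum_iH(W\mid\zeta_{\ne i})\le3pR\log(2p).$$
The last step uses $H(W\mid\zeta_{\ne i})\le\Pr[i\text{ active}]\log(2p)$. Thus some value $W^*$ has probability at least $(2p)^{-3pR}\ge\delta$. Let $A=\{w:W(w,\xi)=W^*\text{ for some }\xi\}$. ∎

The second consequence is a discrete analogue of Austin's junta theorem [3]; see also [4].

**Lemma 8.** For each $\varepsilon>0$ there is an integer $d_0(\varepsilon)\ge1$ with the following property. For every finite $Z$ and every $A\subseteq C^Z$ there are $f_A,g_A:C^Z\to[0,1]$ such that:

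* $f_A=1$ on $A$, and $f_A(w)>0$ only if $w$ has a neighbor in $A$;
* $g_A$ depends on at most $d_0(\varepsilon)$ coordinates, and $\mathbb E|f_A-g_A|\le\varepsilon$.

*Proof.* Apply Lemma 6 in dimension one to the indicator function of $A$. The function $h=\dim W$ is $\{0,1\}$-valued, and its activity probabilities sum to at most $3p$. Each atom of $\zeta_i$ has probability at least $1/(3p)$. Let $h'$ be the approximation given by Friedgut's theorem. Take $f_A=\mathbb E_\xi h$ and $g_A=\mathbb E_\xi h'$. ∎

## 4. A lemma on intersecting lists

Let $d,m,s$ be positive integers and put $K=5d^{d+2}$. Let $\mu$ be the product probability measure on $\mathcal T=\{0,\dots,m\}^s$ in which $\Pr[t_j=k]$ is proportional to $K^{-k}$. Lowering a positive coordinate of a point by one multiplies its measure by $K$.

**Lemma 9.** Let $G\subseteq\mathcal T\setminus\{0\}$. Suppose each $t\in G$ has a set $L(t)$ of size at most $d$, and that for all $t,t'\in G$, not necessarily distinct:

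1. if $\|t-t'\|_1\le2d$, then $L(t)\cap L(t')\neq\emptyset$;
2. if $t$ and $t'$ have disjoint supports, then $L(t)\cap L(t')=\emptyset$.

Then $\mu(G)\le2/5$.

*Proof.* **Step 1: find a label that survives every unit move.** For $q\in\mathcal T$ and $r\ge0$, let
$$\mathcal L_r(q)=\{L(t):t\in G,\ \|t-q\|_1\le r\}.$$
A *transversal* of this family is a set that meets all its members. Let $\tau_r(q)$ be the minimum size of a transversal.

There are at most $d^{\tau_r(q)}$ minimum transversals. Indeed, each one can be built by repeatedly choosing an element of the first member not yet met.

Let $L^*(q)$ be the union of all minimum transversals of $\mathcal L_r(q)$, over those $r\in\{1,3,\dots,2d-1\}$ for which $\tau_r(q)\le d$. Then
$$|L^*(q)|\le d\cdot d^d\cdot d=d^{d+2}.$$

Fix $t\in G$. By condition 1, $L(t)$ is a transversal of $\mathcal L_{2d}(t)$. Hence
$$1\le\tau_0(t)\le\tau_2(t)\le\dots\le\tau_{2d}(t)\le d .$$
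These are $d+1$ integers, so $\tau_{r-1}(t)=\tau_{r+1}(t)$ for some odd $r\le2d-1$. Let $S$ be a minimum transversal of $\mathcal L_{r+1}(t)$, and choose $y(t)\in S\cap L(t)$.

If $\|q-t\|_1=1$, then $\mathcal L_{r-1}(t)\subseteq\mathcal L_r(q)\subseteq\mathcal L_{r+1}(t)$. So $S$ is also a minimum transversal of $\mathcal L_r(q)$. We conclude that
$$y(t)\in L^*(q)\quad\text{whenever }\|q-t\|_1=1.\tag{1}$$

**Step 2: move to heavier points.** Let $G_y=\{t\in G:y(t)=y\}$. By condition 2, the supports of the members of $G_y$ form an intersecting family $\mathcal F_y$.

Katona's theorem applies to every subfamily of $\mathcal F_y$ whose members have equal size. By Hall's theorem, we can therefore choose $c_y(J)\in J$ for each $J\in\mathcal F_y$ so that $J\mapsto J\setminus\{c_y(J)\}$ is injective.

For $t\in G_y$, obtain $q(t)$ by lowering coordinate $c_y(\operatorname{supp}t)$ by one. This map is at most two-to-one on $G_y$. To see this, let $J=\operatorname{supp}t$. The support of $q(t)$ is either $J$ or $J\setminus\{c_y(J)\}$. In each of the two cases, $q(t)$ determines $J$ and hence $t$.

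We have $\mu(q(t))=K\mu(t)$, and $y(t)\in L^*(q(t))$ by (1). Therefore
$$K\mu(G)=\sum_y\sum_{t\in G_y}\mu(q(t))\le2\sum_{q\in\mathcal T}\mu(q)\,|L^*(q)|\le2d^{d+2}.\qquad∎$$

## 5. The reduction

### Constants

Put
$$\varepsilon=\frac{\delta^2}{200N},\qquad d=2N\,d_0(\varepsilon),\qquad m=2dp,\qquad Q=\tfrac1{pm}\mathbb Z/\mathbb Z .$$
Call $t\in\mathcal T$ *full* if some coordinate equals $m$. Choose $s$ so large that the full vectors have $\mu$-measure at least $0.9$. Then put
$$\eta=\frac1{10d^2},\qquad \sigma=\frac1{10d^2(m+1)^{2s}} .$$
Take an $\eta$-smooth Label Cover instance with soundness $\sigma$ and maximum degree at most a constant $\Delta_0$. All constants depend only on $R$, and the alphabets are chosen last.

### Frames and views

Let $\mathcal I$ be the set of all subsets of $[s]$. A *frame* is a tuple of edges $\mathbf e=(e_I)_{I\in\mathcal I}$.

For nonempty $J\subseteq[s]$, the *view* $\omega_J(\mathbf e)$ consists of $J$ and one item for each $I\in\mathcal I$. We also define two product sets $\Lambda_J$ and $\Lambda_J^-$, each with one factor for every $I\in\mathcal I$. The items and factors are as follows.

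| Case | Item in the view | Factor of $\Lambda_J$ | Factor of $\Lambda_J^-$ |
|---|---|---|---|
| $J\subseteq I$ | $u(e_I)$ | $\Sigma$ | $\Sigma$ |
| $J\cap I=\emptyset$ | $v(e_I)$ | $\Gamma$ | $\Gamma$ |
| otherwise | $e_I$ | $\Sigma$ | $\Gamma$ |

Put $\Lambda=\Sigma^{\mathcal I}$, $Y=\Gamma^{\mathcal I}$ and $\Lambda_j=\Lambda_{\{j\}}$. For $j\in J$, a frame defines maps
$$\Lambda\longrightarrow\Lambda_J\longrightarrow\Lambda_j\longrightarrow\Lambda_J^-\longrightarrow Y.\tag{2}$$
Each map applies $\pi_{e_I}$ in the factors that change from $\Sigma$ to $\Gamma$, and is the identity in the others. Two facts follow from the table.

* The two middle maps use only edges from the third case. They are therefore determined by the view.
* The composite $\Lambda\to\Lambda_j$ does not depend on $J$. The composite $\Lambda_J\to\Lambda_J^-$ does not depend on $j$. The composite $\Lambda\to Y$ depends on neither.

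For a function $\theta$ on any of the sets in (2), write $\theta^{\mathbf e}$ for its pullback to $\Lambda$.

### The matrix

An *index* is a pair $(\omega,\theta)$, where $\omega$ is a view with set $J$ and $\theta:\Lambda_J\to Q$ is any function. The index *belongs to* every frame that has $\omega$ as a view. Both the rows and the columns of $M$ are the indices.

For indices $\varphi=(\omega,\theta)$ and $\psi=(\omega',\theta')$ belonging to $\mathbf e$, and for $c\in\{0,\frac12\}$, put
$$D^c_{\mathbf e}(\varphi,\psi)=\max_{\kappa\in\Lambda}\big|\theta^{\mathbf e}(\kappa)-\theta'^{\,\mathbf e}(\kappa)-c\big| .$$
Define
$$M_{\varphi\psi}=\begin{cases}+1&\text{if }D^0_{\mathbf e}(\varphi,\psi)\le5/p\text{ for some common frame }\mathbf e,\\ -1&\text{if }D^{1/2}_{\mathbf e}(\varphi,\psi)\le5/p\text{ for some common frame }\mathbf e.\end{cases}$$
All other entries are missing.

There are $|E|^{2^s}$ frames. At most a constant number $n_0$ of indices belong to each frame, and each index belongs to at most $\Delta_1=\Delta_0^{2^s}$ frames. So the construction takes polynomial time, each row and column has at most $n_0\Delta_1$ observed entries, and
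$$|\Omega|\le n_0^2\,|E|^{2^s}.\tag{3}$$

**Conflicts.** Some entry might receive both values. We show below that this cannot happen for a satisfiable formula. If it happens, output instead the fixed square matrix of order $2^{R+1}$ whose rows list all sign vectors in the first $R+1$ columns, with all other entries missing.

This matrix satisfies (b), because it contains an identity pattern of order $R+1$. It also satisfies (a) with a constant $\gamma$. Indeed, if $\operatorname{rank}X\le R$, the first $R+1$ columns of $X$ satisfy a nontrivial linear relation. Then $X$ cannot match the signs of a row that agrees in sign with the coefficients of that relation.

### Completeness

Let $\ell$ satisfy every edge. A view $\omega$ with set $J$ determines a point $\kappa_\omega\in\Lambda_J$. Its component at $I$ is $\ell(v(e_I))$ if $J\cap I=\emptyset$, and $\ell(u(e_I))$ otherwise. Define the *phase* of $\varphi=(\omega,\theta)$ to be $\alpha(\varphi)=\theta(\kappa_\omega)$.

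In any frame, the point $(\ell(u(e_I)))_I\in\Lambda$ maps to $\kappa_\omega$ for every view $\omega$ of that frame. Since $5/p=1/12$, we obtain
$$\begin{aligned}M_{\varphi\psi}=+1&\ \Longrightarrow\ |\alpha(\varphi)-\alpha(\psi)|\le\tfrac1{12},\\ M_{\varphi\psi}=-1&\ \Longrightarrow\ |\alpha(\varphi)-\alpha(\psi)-\tfrac12|\le\tfrac1{12}.\end{aligned}\tag{4}$$
In particular, there is no conflict.

Measure angles in full turns. Let $a_\varphi\in\{(\pm1,0),(0,\pm1)\}$ have the angle nearest to $\alpha(\varphi)$. Let $b_\psi\in\{(\pm1,\pm1)\}$ have the angle nearest to $\alpha(\psi)$. Break ties counterclockwise. Then $X_{\varphi\psi}=\langle a_\varphi,b_\psi\rangle$ is a $\pm1$ matrix.

The angle between $a_\varphi$ and $b_\psi$ is an odd multiple of $1/8$. If $M_{\varphi\psi}=+1$, it has magnitude at most $\frac1{12}+\frac18+\frac18<\frac38$. So it is $\pm\frac18$, and $X_{\varphi\psi}=1$. The same argument shifted by $1/2$ handles $M_{\varphi\psi}=-1$. Thus $X$ completes $M$.

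Adding the constant $1/4$ to $\theta$ permutes the $n$ indices. Hence the four row vectors occur equally often, and so do the four column vectors. It follows that
$$\sum_\varphi a_\varphi a_\varphi^{\mathsf T}=\tfrac n2I,\qquad \sum_\psi b_\psi b_\psi^{\mathsf T}=nI.$$
So $X$ has rank 2, both nonzero singular values equal $n/\sqrt2$, and the coherence is 1.

## 6. Soundness

Assume that the Label Cover value is at most $\sigma$ and that there is no conflict.

### Blocks

For a view $\omega$ with set $J$, let $Z_\omega$ be the image of $\Lambda_J$ in $\Lambda_J^-$. Pulling back embeds $C^{Z_\omega}$ as a subgroup of $Q^{\Lambda_J}$. This embedding is determined by $\omega$.

A *block* is a set of indices $(\omega,\theta)$ in which $\omega$ is fixed and $\theta$ ranges over one coset of this subgroup. Fix a representative of each coset. This identifies each block with $C^{Z_\omega}$. Neighbors in a block have pullbacks to $\Lambda$ that differ by at most $1/p$ everywhere.

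**Proposition 10.** Assign two menus $\mathcal A(P),\mathcal B(P)$ to each block $P$, in any way. Then at least $2/5$ of all frames $\mathbf e$ have the following property. There are blocks $P,P'$ belonging to $\mathbf e$ such that, for all $A\in\mathcal A(P)$, all $B\in\mathcal B(P')$ and both $c\in\{0,\frac12\}$, some $(\varphi,\psi)\in A\times B$ satisfies $D^c_{\mathbf e}(\varphi,\psi)\le3/p$.

*Proof.* For each block $P$ and each $A\in\mathcal A(P)\cup\mathcal B(P)$, fix $f_A,g_A$ as in Lemma 8. Let $S(P)\subseteq Z_\omega$ be the set of coordinates used by these functions $g_A$, and put
$$\operatorname{err}_P=\sum_{A\in\mathcal A(P)\cup\mathcal B(P)}|f_A-g_A| .$$
Then $|S(P)|\le d$ and $\mathbb E\operatorname{err}_P\le2N\varepsilon$. These choices depend only on the block.

**The experiment.** Choose a uniform frame $\mathbf e$. Independently, for each $j\in[s]$, choose a uniform function
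$$z_j:\Lambda_j\to\{0,\tfrac1p,\dots,\tfrac{p-1}p\}\subset\mathbb R.$$
For a full $t$ with support $J$, let $\omega=\omega_J(\mathbf e)$ and define
$$\theta_t=\sum_{j\in J}\frac{t_j}m\,z_j\pmod 1 ,$$
where each $z_j$ is pulled back to $\Lambda_J$. Then $(\omega,\theta_t)$ is an index. Let $P_t$ be its block and let $w_t\in C^{Z_\omega}$ be its position in that block. *The block $P_t$ is determined by $t$, $z$ and the view $\omega$.*

Let $\beta_t:Z_\omega\to Y$ be the restriction of the last map in (2), and set
$$L(t)=\beta_t(S(P_t))\subseteq Y .$$
Call a full $t$ *good* if both of the following hold:

* **(G1)** $\beta_t$ is injective on $S(P_t)$;
* **(G2)** $\mathbb E_x\operatorname{err}_{P_t}(w_t+x\circ\beta_t)\le20N\varepsilon$, where $x$ is uniform in $C^Y$.

Let $G=G(\mathbf e,z)$ be the set of good vectors.

**Step 1: $\Pr[\mu(G)>2/5]\ge1/2$.** Fix a full $t$ with support $J$.

For (G1), condition on $z$ and $\omega$. This fixes $S(P_t)$. Each $e_I$ with $J\subseteq I$ is still uniform among the edges at its left endpoint, and $\beta_t$ changes only these components. By smoothness, two distinct points of $S(P_t)$ collide with probability at most $\eta$. So (G1) fails with probability at most $d^2\eta=0.1$.

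For (G2), condition on $\mathbf e$ and pick $j$ with $t_j=m$. The corresponding summand of $\theta_t$ is the pullback of a uniform element of $C^{\Lambda_j}$. The map $\Lambda_J\to\Lambda_J^-$ factors through $\Lambda_j$, so the law of $\theta_t$ is invariant under adding any element of $C^{Z_\omega}$. Given $P_t$, the point $w_t$ is therefore uniform, and so is $w_t+x\circ\beta_t$ for each fixed $x$. By Markov's inequality, (G2) fails with probability at most $0.1$.

Thus $\mathbb E\mu(G)\ge0.9\cdot0.8>0.7$. Since $\mu(G)\le1$, the claim follows.

**Step 2: with probability at least $0.9$, all full $t,t'$ with disjoint supports have $L(t)\cap L(t')=\emptyset$.** Fix such $t,t'$, with supports $J,J'$, and consider the component $I=J$. Condition on $z$ and on all edges of the frame except $e_I$.

Since $J\subseteq I$, the block $P_t$ is now a function of $u(e_I)$ alone. The $I$-components of the points of $S(P_t)$ give a list of at most $d$ labels in $\Sigma$ for that vertex. Since $J'\cap I=\emptyset$, the block $P_{t'}$ is a function of $v(e_I)$ alone. It likewise gives a list of at most $d$ labels in $\Gamma$.

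If $L(t)$ meets $L(t')$, then $\pi_{e_I}$ maps a member of the first list to a member of the second. Label every vertex by a uniform member of its list, or arbitrarily if its list is empty. The expected fraction of satisfied edges is at least $d^{-2}$ times the conditional probability that $L(t)$ meets $L(t')$. That probability is therefore at most $d^2\sigma$. A union bound over at most $(m+1)^{2s}$ pairs proves the claim.

**Step 3: finding the blocks.** With probability at least $2/5$, the events of Steps 1 and 2 both hold. So for at least $2/5$ of the frames $\mathbf e$, they both hold for some $z$. Fix such $\mathbf e$ and $z$.

Condition 2 of Lemma 9 holds and $\mu(G)>2/5$. Hence condition 1 fails: there are good $t,t'$ with
$$\|t-t'\|_1\le2d,\qquad L(t)\cap L(t')=\emptyset .$$
We have $\theta_t^{\mathbf e}=\sum_{j\in[s]}(t_j/m)z_j^{\mathbf e}$ modulo 1, and similarly for $t'$. Therefore
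$$|\theta_t^{\mathbf e}-\theta_{t'}^{\mathbf e}|\le2d/m=1/p\quad\text{everywhere on }\Lambda.\tag{5}$$

Take $P=P_t$ and $P'=P_{t'}$. Let $A\in\mathcal A(P)$, $B\in\mathcal B(P')$ and $c\in\{0,\frac12\}\subset C$. For uniform $x\in C^Y$, put
$$w=w_t+x\circ\beta_t,\qquad w'=w_{t'}+(x+c)\circ\beta_{t'} .$$
The random variables $g_A(w)$ and $g_B(w')$ depend only on $x|_{L(t)}$ and $x|_{L(t')}$, respectively. So they are independent.

By (G1), the restriction of $w$ to $S(P)$ is uniform. Hence $\mathbb E_xg_A(w)=\mathbb Eg_A\ge\delta-\varepsilon$. The same bound holds for $g_B(w')$. Using (G2) for both $t$ and $t'$,
$$\mathbb E_x\big[f_A(w)f_B(w')\big]\ge(\delta-\varepsilon)^2-40N\varepsilon\ge\frac{\delta^2}4-\frac{\delta^2}5>0 .$$

So for some $x$, the point $w$ has a neighbor $\varphi\in A$ and the point $w'$ has a neighbor $\psi\in B$. The indices at positions $w$ and $w'$ pull back to $\theta_t^{\mathbf e}+x^{\mathbf e}$ and $\theta_{t'}^{\mathbf e}+x^{\mathbf e}+c$. Together with (5) and $2c=0$, this gives $D^c_{\mathbf e}(\varphi,\psi)\le3/p$. ∎

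### Proof of Theorem 1(a)

Let $X$ be real with rank at most $R$. Perturb its factors slightly to obtain $X'$ of rank at most $R$, with no zero entry and with the same sign as $X$ wherever $X\neq0$. Apply Lemma 5 to $X'$ to assign menus to the blocks.

Consider a frame and blocks $P,P'$ given by Proposition 10. By Lemma 5, $X'$ has constant sign on some $A\times B$ with $A\in\mathcal A(P)$ and $B\in\mathcal B(P')$. By Proposition 10, this biclique contains both an observed $+1$ and an observed $-1$. At one of these entries $X'_{\varphi\psi}M_{\varphi\psi}<0$, and hence $X_{\varphi\psi}M_{\varphi\psi}\le0$.

Each entry arises from at most $\Delta_1$ frames. So there are at least $\frac25|E|^{2^s}/\Delta_1$ such entries. By (3), they form at least a $2/(5\Delta_1n_0^2)$ fraction of $\Omega$. ∎

### Proof of Theorem 1(b)

Suppose $X_{\varphi\psi}=a_\varphi^{\mathsf T}b_\psi$, with $a_\varphi,b_\psi\in\mathbb F^R$, is nonzero where $M=+1$ and zero where $M=-1$.

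On each block $P$, apply Lemma 7 to the row vectors to get $(A_P,W_P)$, and to the column vectors to get $(B_P,W'_P)$. Apply Proposition 10 to the menus $\{A_P\}$ and $\{B_P\}$, obtaining $\mathbf e$, $P$ and $P'$.

Some $(\varphi,\psi)\in A_P\times B_{P'}$ has $D^{1/2}_{\mathbf e}(\varphi,\psi)\le3/p$. All neighbors $\varphi'$ of $\varphi$ and $\psi'$ of $\psi$ then have $D^{1/2}_{\mathbf e}(\varphi',\psi')\le5/p$, so $a_{\varphi'}^{\mathsf T}b_{\psi'}=0$. By Lemma 7, the spaces $W_P$ and $W'_{P'}$ annihilate each other. Hence $X$ vanishes on all of $A_P\times B_{P'}$.

But Proposition 10 with $c=0$ shows that this biclique contains an observed $+1$. This contradiction completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** If $X_{ij}M_{ij}\le0$, then $(X_{ij}-M_{ij})^2\ge1$. So Theorem 1(a) gives the least-squares statement. It also gives a gap of 2 versus $R$ for sign-rank and for real completion rank.

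For an arbitrary field, replace each $-1$ in $M$ by $0$, and do the same in the completion from Section 5. The rows of that completion then have the form $x,\mathbf 1-x,y,\mathbf 1-y$ for two $0/1$ vectors $x,y$. Its rank is at most 3 over every field. In the unsatisfiable case, every completion has rank greater than $R$ by Theorem 1(b). Since $R$ is arbitrary, every constant approximation factor is NP-hard. ∎

**Corollary 3.** Let $H$ be the graph on the columns of $M$ in which two columns are adjacent if some row has opposite observed values in them.

In the satisfiable case, (4) shows that adjacent columns have phases at distance at least $\frac12-\frac16=\frac13$. Coloring by the arcs $[0,\frac13)$, $[\frac13,\frac23)$, $[\frac23,1)$ is therefore proper. The $0/1$ matrix that records equality of colors shows that the minrank is at most 3.

In the unsatisfiable case, suppose a matrix $T$ over some field has rank at most $R$, has nonzero diagonal, and vanishes on adjacent pairs. Pass to an infinite extension field, which preserves rank. For each row $\varphi$ of $M$, define a row of a matrix $X$ by
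$$X_{\varphi,\cdot}=\sum_{\psi:\,M_{\varphi\psi}=+1}c_{\varphi\psi}\,T_{\psi,\cdot}\,.$$
If $M_{\varphi\psi'}=-1$, then $\psi'$ is adjacent to every $\psi$ in the sum, so $X_{\varphi\psi'}=0$. If $M_{\varphi\psi'}=+1$, then $X_{\varphi\psi'}$ is a nonzero linear form in the coefficients $c_{\varphi\psi}$, because $T_{\psi'\psi'}\ne0$. Over an infinite field we can choose the coefficients so that all these finitely many forms are nonzero. Since $\operatorname{rank}X\le R$, this contradicts Theorem 1(b). ∎

## References

1. N. Alon, J. Pach, R. Pinchasi, R. Radoičić, M. Sharir. Crossing patterns of semi-algebraic sets. *J. Combin. Theory A* 111, 2005.
2. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.
3. T. Austin. On the failure of concentration for the $\ell^\infty$-ball. *Israel J. Math.* 211, 2016.
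4. I. Benjamini, D. Ellis, E. Friedgut, N. Keller, A. Sen. Juntas in the $\ell^1$-grid and Lipschitz maps between discrete tori. *Random Structures & Algorithms* 49, 2016.
5. D. Chawin, I. Haviv. Improved NP-hardness of approximation for orthogonality dimension and minrank. arXiv:2301.00732.
6. D. Chawin, I. Haviv. New hardness results for low-rank matrix completion. arXiv:2506.18440.
7. I. Dinur, S. Safra. On the hardness of approximating minimum vertex cover. *Ann. of Math.* 162, 2005.
8. U. Feige. A threshold of $\ln n$ for approximating set cover. *J. ACM* 45, 1998.
9. Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
10. J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. System Sci.* 65, 2002.
11. E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica* 18, 1998.
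12. N. Gillis, F. Glineur. Low-rank matrix approximation with weights or missing data is NP-hard. *SIAM J. Matrix Anal. Appl.* 32, 2011.
13. V. Guruswami, X. Ren, S. Tang. Strong inapproximability for a promise rank problem. arXiv:2605.11545.
14. M. Hardt, R. Meka, P. Raghavendra, B. Weitz. Computational limits for matrix completion. COLT 2014; arXiv:1402.2331.
15. G. Katona. Intersection theorems for systems of finite sets. *Acta Math. Acad. Sci. Hungar.* 15, 1964.
16. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
17. OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, September 2026, github.com/openai/math.
18. R. Peeters. Orthogonal representations over finite fields and the chromatic number of graphs. *Combinatorica* 16, 1996.
19. R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
20. S. Khot. Hardness results for coloring 3-colorable 3-uniform hypergraphs. FOCS 2002.
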